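# Finite type invariants classify hyperbolic surface bundles over $S^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Watanabe filtered the surface bundles over the circle by alternating sums of Torelli surgeries along fibers. We prove that the $\mathbb F_2$-valued invariants of finite type for this filtration distinguish a hyperbolic surface bundle from every other bundle with the same fiber. More strongly, the action of the mapping class group on the finite 2-group quotients of the surface group separates each pseudo-Anosov conjugacy class from all other conjugacy classes. The proof counts fixed points in configuration spaces of the fiber, and then recovers closed curves on the fiber from periodic orbits.

## 1. Introduction

The Lefschetz zeta function of a surface bundle over $S^1$ sees only the characteristic polynomial of the monodromy on homology. Ohtsuki [Oh] and Lescop [Les] constructed equivariant perturbative invariants that go beyond it. Watanabe [Wa] realized Lescop's construction, for surface bundles, as a count of graphs made of flow lines. He introduced a filtration by Torelli surgeries along fibers, showed that his invariants are of finite type for it, and asked for its graded quotients. Behind this lies the basic question about any theory of finite type invariants: do the invariants, taken together, classify the objects? The LMO invariant does not classify lens spaces [BL], and whether it classifies integral homology spheres is a long-standing question (see [MM]).

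In this paper we answer the question for hyperbolic surface bundles. Finite type invariants with values in $\mathbb F_2$ distinguish such a bundle from every other bundle with the same fiber (Theorem 3.2).

We also prove a stronger statement about the mapping class group $\mathcal M$ of a surface, possibly punctured, with fundamental group $\pi$. Let $\varphi$ be pseudo-Anosov and let $\psi$ not be conjugate to it. Then $\pi$ has a characteristic quotient $Q$, a finite 2-group, such that $\varphi$ and $\psi$ are not conjugate in the image of $\mathcal M$ in $\operatorname{Out}(Q)$ (Theorem 3.3). In particular, pseudo-Anosov conjugacy classes are closed in the profinite topology of $\mathcal M$, and they are separated by the Johnson filtration.

Grossman [Gr] and Paris [Pa] showed that finite quotients of $\pi$, respectively $p$-group quotients, distinguish *elements* of $\mathcal M$. The closest earlier result on conjugacy classes is due to Liu [Liu]: the outer actions on *all* characteristic finite quotients of $\pi$ determine a mapping class up to conjugacy and finite ambiguity. For the once-punctured torus see also [BRW]. Liu allows conjugation in the whole group $\operatorname{Out}(Q)$, so neither his theorem nor ours contains the other. We borrow from him the idea of matching periodic orbits by Lefschetz numbers of covers. His argument relies on separability properties of 3-manifold groups in all finite quotients, which give no control over 2-groups. We know of no earlier classification of pseudo-Anosov classes on general surfaces by 2-group or nilpotent quotients, even up to finite ambiguity.

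The proof has two parts.

First, we show that a conjugacy in the completed mapping class group survives the removal of any finite set of periodic orbits. The difficulty is cancellation between fixed points of opposite index. We count fixed configurations of points, as Jiang and Zheng did for braids [JZ]. The configuration of all odd-pronged singularities cannot cancel, because it is the only one of its size that makes the dilatation a homological eigenvalue of a cover. Without removing those points the dilatation is invisible in the homology of finite covers [Mc2]. After removing them there is no further cancellation.

Second, we write any closed curve on the fiber as a profinite limit of periodic orbits. Using Fried's transverse surfaces [Fr], we arrange that these orbits are determined by their homology classes in the complement of finitely many other orbits. This forces the conjugating element, after a correction by the monodromy, to send honest curves to honest curves.

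### 1.1. Conventions

Surfaces are oriented and mapping classes preserve orientation. A surface bundle is oriented, has an oriented base, and is identified with the conjugacy class of its monodromy. We write $\mathbb Z_2$ for the 2-adic integers and $\mathbb F_2$ for the field with two elements. In a profinite group, $\overline{\langle f\rangle}$ is the closed subgroup generated by $f$. Recall that $f^{k!}\to1$ as $k\to\infty$.

### 1.2. Organization

In §2 we collect facts on mapping classes and completions. In §3 we state the theorems and reduce them to Theorem 3.4. The two parts of the argument occupy §4 and §5, and §6 finishes the proof.

## 2. Preliminaries

### 2.1. Marked points and lifts

Let $F$ be a closed connected surface, and let $P_0\subset F$ be a finite set with $\chi(F\setminus P_0)<0$. Let $\mathcal M$ be the mapping class group of $(F,P_0)$; its elements may permute $P_0$. Fix further distinct points $*_1,*_2,\dots$ and put $P_r=P_0\cup\{*_1,\dots,*_r\}$. We use the following notation.

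- $\mathcal M_r$ is the mapping class group of $F$ fixing $P_r$ pointwise.
- $S_r$ is the compact surface obtained by blowing up each point of $P_r$ to a circle.
- $K_r=\pi_1(F\setminus P_r,*_{r+1})$.

Birman's exact sequence is
$$1\to K_r\to\mathcal M_{r+1}\to\mathcal M_r\to1.$$

Let $h:S_r\to S_r$ represent $f\in\mathcal M_r$. We identify $K_r$ with the deck group of the universal cover of $S_r$, and the elements of $\mathcal M_{r+1}$ over $f$ with the lifts of $h$. If $f$ has infinite order, the preimage $G_f\subset\mathcal M_{r+1}$ of $\langle f\rangle$ is the fundamental group of the mapping torus.

For a fixed point $z$ of $h$, the lifts that fix a point over $z$ form a $K_r$-conjugacy class. We write $[h,z]$ for any member of it. This is the mapping class of $h$ with $z$ as a new marked point; if $z\in\partial S_r$, first attach a collar on which $h$ is a product. In $G_f$, the element $[h^n,z]$ represents the closed orbit of length $n$ through $z$. In the same way, a homeomorphism $h$ of $F$ fixing $P_0$ and a tuple $\mathbf x$ of $r$ distinct unmarked fixed points give $[h,\mathbf x]\in\mathcal M_r$.

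We call a class *reducible* if it fixes an oriented simple closed curve that is neither null-homotopic nor peripheral. On a surface that carries pseudo-Anosov classes, every other class has a reducible power. If $z\in\partial S_r$, then $[h,z]$ is reducible.

### 2.2. Pseudo-Anosov maps

We use the same letter for a pseudo-Anosov class, its affine representative on $F$, and the induced map of $S_r$. In flat coordinates the derivative is $\pm\operatorname{diag}(\lambda,\lambda^{-1})$, where $\lambda>1$ is the dilatation. The periodic points are countable and dense [FLP]. We need two more facts.

**(P1)** An unmarked fixed point with $k\ge2$ prongs has index $1-k$ if its prongs are fixed, and index $1$ otherwise. The boundary circle over a marked $k$-pronged point contains fixed points only if the prongs are fixed. These points then give a single class $[f,z]$ and have total index $-k$. There are finitely many periodic points on $\partial S_r$.

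**(P2)** The spectral radius on $H_1$ of a pseudo-Anosov map of a compact surface is at most $\lambda$, with equality if and only if the foliations are orientable. In that case exactly one eigenvalue, counted with multiplicity, has modulus $\lambda$. See [Mc1, §5] and [BB, §4].

**Lemma 2.1.** *Let $g\in\mathcal M_r$ be pseudo-Anosov. There is a finite directed graph, with edges labelled by lifts of $g$, that has the following properties.*

1. *The composite of the labels along a closed path of length $n$ is $[g^n,z]$ for some fixed point $z\in S_r$ of $g^n$.*
2. *Apart from finitely many periodic points $z$, every $[g^n,z]$ arises in this way up to $K_r$-conjugacy.*

*Proof.* Take a Markov partition with no singular or marked point in the interior of a rectangle [FLP]. Choose a lift $\tilde R_i$ of each rectangle $R_i$. For each component of $g(\operatorname{Int}R_i)\cap\operatorname{Int}R_j$ draw an edge $i\to j$. Label it by the lift of $g$ that carries the corresponding vertical strip of $\tilde R_i$ into $\tilde R_j$.

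The composite along a closed path maps a vertical strip of some $\tilde R_i$ affinely onto a horizontal strip of $\tilde R_i$. So it fixes a point of the closed rectangle. If this point is marked, a side through it is preserved, and we get a fixed point on the boundary circle. This proves (1).

Only finitely many periodic orbits meet $\partial S_r$ or the sides of the rectangles. The itinerary of any other orbit is a closed path, which proves (2). ∎

### 2.3. Towers of completions

Let $\widehat K_r$ be the pro-2 completion of $K_r$. We use three known facts.

- The group $\widehat K_r$ has trivial center [MT, §1].
- The group $K_r$ embeds in $\widehat K_r$, and two of its elements that are conjugate in $\widehat K_r$ are conjugate in $K_r$. See [Pa], and [LS, Proposition I.4.8] for free groups.
- The map $\mathcal M\to\operatorname{Out}(\widehat K_0)$ is injective. This follows from the previous fact, since a mapping class that fixes all conjugacy classes is trivial [Gr].

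**Definition 2.2.** A *tower* is a sequence of profinite groups $\widehat{\mathcal M}_r$, containing $\mathcal M_r$ as a dense subgroup, with two properties. The maps that forget any of the points $*_i$ extend continuously. Birman's sequences extend to exact sequences
$$1\to\widehat K_r\to\widehat{\mathcal M}_{r+1}\to\widehat{\mathcal M}_r\to1. \tag{2.1}$$
We call the elements of $\mathcal M_r\subset\widehat{\mathcal M}_r$ *discrete*, and we put $\Pi_r=\ker(\widehat{\mathcal M}_r\to\widehat{\mathcal M}_0)$.

Let $\mathcal U_r\subset\mathcal M_r$ be the kernel of the action on $H_1(F;\mathbb F_2)$. The first tower below consists of relative pro-2 completions in the sense of [HaM].

**Lemma 2.3.**

1. *The groups $\widehat{\mathcal M}_r=\varprojlim\mathcal M_r/N$ form a tower, where $N\subset\mathcal U_r$ runs over the normal subgroups of $\mathcal M_r$ such that $\mathcal U_r/N$ is a finite 2-group.*
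2. *There is a tower in which $\widehat{\mathcal M}_0$ is the closure of $\mathcal M_0$ in $\operatorname{Out}(\widehat K_0)$.*

*Proof.* (1) The forgetful maps respect the subgroups $\mathcal U_r$, so they extend. The kernel of $\widehat{\mathcal M}_{r+1}\to\widehat{\mathcal M}_r$ is the closure of $K_r$. Since $K_r\subset\mathcal U_{r+1}$, this closure is a quotient of $\widehat K_r$.

The group $\mathcal U_{r+1}$ acts unipotently on $H_1(K_r;\mathbb F_2)$. Hence it acts through a 2-group on each characteristic finite 2-group quotient of $K_r$, and so $\widehat{\mathcal M}_{r+1}$ acts on $\widehat K_r$. As $\widehat K_r$ has trivial center, (2.1) is exact. Likewise $\widehat{\mathcal M}_0$ maps to $\operatorname{Out}(\widehat K_0)$. Thus $\mathcal M_0$ embeds in its completion, and by induction so does $\mathcal M_r$.

(2) Start with the tower (1). By (2.1), $\Pi_r$ is the pro-2 completion of the pure braid group of $F\setminus P_0$ on $r$ strands, and it has trivial center.

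Consider the outer automorphisms of $\Pi_{r+1}$ that preserve the kernels of the forgetful maps and the cuspidal inertia subgroups up to conjugacy. Hoshi and Mochizuki [HoM, Theorem B] proved that, for $r\ge1$, such an outer automorphism is determined by the one it induces on $\Pi_r$. Hence the kernel $Z_0$ of $\widehat{\mathcal M}_0\to\operatorname{Out}(\Pi_r)$ does not depend on $r\ge1$.

The centralizer $Z_r$ of $\Pi_r$ in $\widehat{\mathcal M}_r$ maps isomorphically onto $Z_0$. The forgetful maps respect these centralizers. So the groups $\widehat{\mathcal M}_r/Z_r$ form the required tower. ∎

## 3. Finite type invariants and the main theorems

### 3.1. The filtration

In this subsection $P_0=\emptyset$. Let $\mathcal I\subset\mathcal M$ be the Torelli group. Cutting the mapping torus of $\varphi$ along $n$ fibers and regluing by $\tau_1,\dots,\tau_n\in\mathcal I$ gives the mapping torus of $\tau_1\cdots\tau_n\varphi$.

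**Definition 3.1.** A class function $v$ on $\mathcal M$, with values in an abelian group, is of *finite type* if there is an $n$ such that its linear extension satisfies
$$v\big((1-\tau_1)\cdots(1-\tau_n)\varphi\big)=0\qquad\text{for all }\tau_1,\dots,\tau_n\in\mathcal I,\ \varphi\in\mathcal M.$$

These are the alternating sums that span the filtration $\mathcal F_n(M,\kappa)$ of [Wa, §5.3]. We allow every Torelli class as a surgery, and we allow coefficients other than $\mathbb Q$.

**Theorem 3.2.** *Let $F$ be closed of genus at least 2. Let $\varphi\in\mathcal M$ be pseudo-Anosov and let $\psi\in\mathcal M$ be arbitrary. If $v(\varphi)=v(\psi)$ for every $\mathbb F_2$-valued finite type invariant $v$, then $\varphi$ and $\psi$ are conjugate.*

By Thurston's theorem, the bundles with pseudo-Anosov monodromy are exactly the hyperbolic ones.

### 3.2. Conjugacy in 2-group quotients

Now $P_0$ is arbitrary again.

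**Theorem 3.3.** *Let $\varphi\in\mathcal M$ be pseudo-Anosov and let $\psi\in\mathcal M$ be arbitrary. Suppose that $\varphi$ and $\psi$ are conjugate in the image of $\mathcal M$ in $\operatorname{Out}(K_0/N)$, for every characteristic subgroup $N\subset K_0$ of 2-power index. Then they are conjugate in $\mathcal M$.*

Both theorems follow from a description of all conjugating elements.

**Theorem 3.4.** *Fix a tower. Let $f\in\mathcal M_0$ be pseudo-Anosov, and let $b\in\widehat{\mathcal M}_0$ be such that $g=bfb^{-1}$ is discrete. Then there are $\xi\in\overline{\langle f\rangle}$ and $\theta\in\mathcal M_0$ such that $b\xi$ and $\theta$ have the same image in $\operatorname{Out}(\widehat K_0)$. In particular $\theta f\theta^{-1}=g$.*

*Proof of Theorem 3.2.* Use the tower of Lemma 2.3(1). In each finite quotient $\mathcal M/N$ occurring there, the image of $\mathcal I$ is a 2-group. The augmentation ideal of a finite 2-group over $\mathbb F_2$ is nilpotent. So every $\mathbb F_2$-valued class function on $\mathcal M/N$ is of finite type, and $\varphi,\psi$ are conjugate in every $\mathcal M/N$. By compactness they are conjugate in $\widehat{\mathcal M}_0$, and Theorem 3.4 applies. ∎

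*Proof of Theorem 3.3.* By compactness, $\psi=b\varphi b^{-1}$ for some $b$ in the closure of $\mathcal M$ in $\operatorname{Out}(\widehat K_0)$. After conjugating $\psi$ in $\mathcal M$, we may assume that $b$ lies in the closure of $\mathcal M_0$. Apply Theorem 3.4, with the tower of Lemma 2.3(2), to a power $f=\varphi^m\in\mathcal M_0$. Since $\xi$ commutes with $\varphi$, the classes $\theta\varphi\theta^{-1}$ and $\psi$ agree in $\operatorname{Out}(\widehat K_0)$. Hence they are equal. ∎

From now on a tower is fixed.

## 4. Removing periodic orbits

### 4.1. The completed Lefschetz class

Let $\alpha\in\widehat{\mathcal M}_{r+1}$ lie over a discrete element $f$, represented by $h:S_r\to S_r$. Let $I(\alpha)$ be the total index of the fixed points $z$ of $h$ for which $[h,z]$ is $\widehat K_r$-conjugate to $\alpha$. Put
$$L(f)=\sum_\alpha I(\alpha)\,[\alpha],$$
a finite sum over $\widehat K_r$-conjugacy classes. This is the image of the generalized Lefschetz number of $f$ [Ji].

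**Lemma 4.1.** *The number $I(\alpha)$ does not depend on $h$. If $\beta\in\widehat{\mathcal M}_{r+1}$ and $\beta\alpha\beta^{-1}$ also lies over a discrete element, then $I(\beta\alpha\beta^{-1})=I(\alpha)$.*

*Proof.* Let $N\subset\widehat K_r$ be open and characteristic, and let $S_N\to S_r$ be the corresponding cover. The group $\widehat{\mathcal M}_{r+1}$ acts by conjugation on $N^{\rm ab}=H_1(S_N;\mathbb Z_2)$, and $N$ acts trivially. Put
$$\Lambda_N(\alpha)=\epsilon-\operatorname{tr}(\alpha\mid N^{\rm ab}),$$
where $\epsilon=2$ if $S_r$ is closed and $\epsilon=1$ otherwise. Let $C_N(\alpha)$ be the number of elements of $\widehat K_r/N$ fixed by $\alpha$. Both numbers are invariant under conjugation in $\widehat{\mathcal M}_{r+1}$.

Modulo $N$, the element $\alpha$ is a lift of $h$. It defines a map of $S_N$ with Lefschetz number $\Lambda_N(\alpha)$. Over a fixed point $z$ of $h$, this map has $C_N(\alpha)$ fixed points if $[h,z]$ is $\widehat K_r$-conjugate to $\alpha$ modulo $N$, and none otherwise. There are finitely many fixed point classes, and $\widehat K_r$-conjugacy classes are compact. Therefore $I(\alpha)=\Lambda_N(\alpha)/C_N(\alpha)$ for all small $N$. ∎

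### 4.2. Even maps

We call a pseudo-Anosov class in $\mathcal M_r$ *even* if every unmarked singularity has an even number of prongs. Let $S^{(1)}\to S_r$ be the mod 2 homology cover, and let $S^{(2)}\to S^{(1)}$ be the mod 2 homology cover of $S^{(1)}$. The foliations become orientable on $S^{(1)}$ exactly when the class is even.

**Lemma 4.2.** *Let $f\in\mathcal M_r$ be an even pseudo-Anosov class, and let $g\in\mathcal M_r$ be conjugate to $f$ in $\widehat{\mathcal M}_r$. Then $g$ is pseudo-Anosov and $\lambda(g)\ge\lambda(f)$. Equality holds if and only if $g$ is even.*

*Proof.* Consider the action on $N^{\rm ab}$, as in Lemma 4.1. It shows that each lift of $g$ to $S^{(i)}$, for $i=1,2$, has the same characteristic polynomial on $H_1$ as some lift of $f$. By (P2), its spectral radius is $\lambda(f)$ and is attained by exactly one eigenvalue, counted with multiplicity. The same holds for powers.

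Suppose that $g$ is not pseudo-Anosov. After passing to a power, a representative of $g$ preserves an essential non-peripheral curve $e$. We may also assume that a lift preserves each piece of $S^{(1)}$ and of $S^{(2)}$ cut along the preimage of $e$. By the Mayer–Vietoris sequence, the eigenvalues of modulus greater than 1 are, with multiplicity, those of the pieces. So some piece $Y\subset S^{(1)}$ carries the top eigenvalue.

Take a boundary curve of $Y$ over $e$. Either it is nonseparating, or its other side contains a nonseparating curve or an arc between two boundary components of $S^{(1)}$. In each case the map $H_1(Y;\mathbb F_2)\to H_1(S^{(1)};\mathbb F_2)$ is not onto. Hence the preimage of $Y$ in $S^{(2)}$ is disconnected. The rational homology of each component maps equivariantly onto $H_1(Y;\mathbb Q)$. So the top eigenvalue occurs at least twice on $S^{(2)}$, a contradiction.

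Thus $g$ is pseudo-Anosov. The remaining assertions follow from (P2) applied on $S^{(1)}$. ∎

**Lemma 4.3.** *Let $f\in\mathcal M_r$ be an even pseudo-Anosov class that fixes its unmarked singularities and their prongs. Let $\beta\in\widehat{\mathcal M}_{r+1}$ lie over $b$, and suppose that $g=bfb^{-1}$ is discrete. Then for every $n\ge1$ and every fixed point $z\in S_r$ of $f^n$, there is a fixed point $z'\in S_r$ of $g^n$ such that $\beta[f^n,z]\beta^{-1}$ is $\widehat K_r$-conjugate to $[g^n,z']$.*

*Proof.* By Lemma 4.1 it suffices to show that $I([f^n,z])\ne0$. A lift of $f^n$ either preserves or reverses the orientation of the horizontal foliation on $S^{(1)}$. Which case occurs depends only on the $\widehat K_r$-conjugacy class of the lift.

In the first case, all its fixed points have fixed prongs, so their indices are negative by (P1). In the second case no prong is fixed. All its fixed points are then regular interior points of index $1$. In neither case is there cancellation. ∎

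### 4.3. Lifting the conjugacy

**Proposition 4.4.** *Let $f\in\mathcal M_0$ be pseudo-Anosov, and let $g=bfb^{-1}$ be discrete, with $b\in\widehat{\mathcal M}_0$. Then $g$ is pseudo-Anosov.*

*Let $\mathbf x=(x_1,\dots,x_r)$ be distinct unmarked periodic points of $f$, beginning with all its unmarked odd-pronged singularities. Then for every sufficiently divisible $m$, there are a tuple $\mathbf y$ of distinct unmarked fixed points of $g^m$ and an element $b_r\in\widehat{\mathcal M}_r$ over $b$ such that*
$$b_r[f^m,\mathbf x]\,b_r^{-1}=[g^m,\mathbf y].$$
*Both $[f^m,\mathbf x]$ and $[g^m,\mathbf y]$ are even.*

*Proof.* Pass to a power. We may then assume that $f$ fixes the points $x_i$ and all singularities with their prongs. We may also assume that $g$ is either reducible, or pseudo-Anosov and fixes its singularities with their prongs.

*Counting configurations.* For $h\in\mathcal M_0$ we define an integer combination $L_s(h)$ of $\Pi_s$-conjugacy classes of discrete elements of $\widehat{\mathcal M}_s$ over $h$. Put $L_0(h)=h$. Obtain $L_{s+1}(h)$ from $L_s(h)$ by replacing each term $h_s$ by $L(h_s)$. By Lemma 4.1 this does not depend on the discrete representatives chosen, and
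$$b\,L_s(f)\,b^{-1}=L_s(g). \tag{4.1}$$

If $h_s$ is reducible, represent it by a map that is the identity on an essential annulus. Every term of $L(h_s)$ is then reducible. Hence, if $h$ is reducible, all terms of $L_s(h)$ have reducible representatives. If $h$ is pseudo-Anosov, then boundary fixed points give reducible classes, and induction gives
$$L_s(h)=\sum_{\mathbf z}\Big(\prod_{i=1}^s\operatorname{ind}(h,z_i)\Big)[h,\mathbf z]+(\text{reducible classes}). \tag{4.2}$$
Here $\mathbf z$ runs over the $s$-tuples of distinct unmarked fixed points of $h$.

*The odd singularities.* Let $\mathbf s=(x_1,\dots,x_s)$ list the unmarked odd-pronged singularities of $f$. The class $[f,\mathbf s]$ is even. By Lemma 4.2, a term of $L_s(f)$ conjugate to it is not reducible, so it has the form $[f,\mathbf z]$. This class has dilatation $\lambda(f)$, so by Lemma 4.2 it is even. Thus $\mathbf z$ is a permutation of $\mathbf s$.

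All permutations of $\mathbf s$ have the same weight in (4.2), and this weight is nonzero by (P1). Therefore $[f,\mathbf s]$ has nonzero coefficient in $L_s(f)$. By (4.1), some $b_s$ over $b$ conjugates $[f,\mathbf s]$ to a term of $L_s(g)$.

By Lemma 4.2 that term is pseudo-Anosov. So $g$ is pseudo-Anosov, the term is $[g,\mathbf y]$ for some tuple $\mathbf y$, and $\lambda(g)\ge\lambda(f)$. Exchanging $f$ and $g$ gives $\lambda(g)=\lambda(f)$. By Lemma 4.2 once more, $[g,\mathbf y]$ is even.

*The other points.* We add $x_{s+1},\dots,x_r$ one at a time. Suppose that $[f,x_1,\dots,x_i]$ is conjugate to $[g,\mathbf y]$ by an element over $b$. Lemma 4.3 gives a fixed point $z'\in S_i$, and an element over $b$ that conjugates $[f,x_1,\dots,x_{i+1}]$ to $[g,\mathbf y,z']$. By Lemma 4.2 the latter class is pseudo-Anosov. So $z'$ is an interior point, and we append it to $\mathbf y$. ∎

## 5. Closed curves from periodic orbits

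In this section $f\in\mathcal M_0$ is pseudo-Anosov, and $\Sigma$ is the set of its singular and marked points. We assume that $f$ fixes $\Sigma$ pointwise. A *rectangle* is a closed embedded flat rectangle in $F\setminus\Sigma$ with horizontal and vertical sides.

For a finite invariant set $\Omega\subset F$, let $M_\Omega$ be the mapping torus of $f$ on $F\setminus\Omega$. A *closed orbit* $\gamma$ is the loop in the mapping torus given by a fixed point $z$ of some $f^N$; it may be a multiple of a shorter orbit. We write $\#(\gamma\cap R)$ for the number of $k$ with $0\le k<N$ and $f^k(z)\in R$.

### 5.1. Chains of rectangles

A *chain* consists of distinct points $x_1,\dots,x_j\notin\Sigma$ and rectangles $B_1,\dots,B_j$, where $j\ge2$ and indices are taken modulo $j$. We require that $f$ fix each $x_i$ with its prongs, and that $x_{i-1},x_i$ be opposite corners of $B_i$.

Let $y_i$ be the corner of $B_i$ on the horizontal side through $x_{i-1}$ and the vertical side through $x_i$. Then $f^k(y_i)$ tends to $x_i$ as $k\to\infty$, and to $x_{i-1}$ as $k\to-\infty$.

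**Lemma 5.1.** *For large $n$ there are points $y_{i,n}$ at distance $O(\lambda^{-n})$ from $y_i$ such that $f^n(y_{i,n})=y_{i+1,n}$. Moreover, $f^n$ maps the thin rectangle with opposite corners $x_i,y_{i,n}$ onto the thin rectangle with opposite corners $x_i,y_{i+1,n}$.*

*Proof.* Take flat coordinates centered at $x_i$, extended along $B_i$ and along $B_{i+1}$. In them $f^n$ is $(p,q)\mapsto(\lambda^np,\lambda^{-n}q)$. Near $B_{i+1}$, the coordinates at $x_i$ and at $x_{i+1}$ differ by a translation and a sign.

Let $y_{i+1}$ have coordinates $(a_i,0)$ at $x_i$ and $(0,a_i')$ at $x_{i+1}$. The required coordinates $(p_i,q_i)$ of $y_{i,n}$ at $x_i$ are the solutions of
$$p_i=\lambda^{-n}(a_i\pm p_{i+1}),\qquad q_{i+1}=a_i'\pm\lambda^{-n}q_i.$$
The right-hand sides are contractions. So there is a unique solution, and it satisfies the stated estimate. ∎

Let $\gamma_n$ be the closed orbit of length $jn$ through $y_{1,n}$. The formula for $f$ gives, for $0\le k\le n$,
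$$f^k(y_{i,n})\ \text{ is within }O(\lambda^{-n/2})\text{ of }\begin{cases}f^k(y_i)&\text{if }k\le n/2,\\ f^{k-n}(y_{i+1})&\text{if }k\ge n/2.\end{cases}\tag{5.1}$$

### 5.2. Counting visits by cohomology classes

The surface used in the next lemma is Fried's pair of pants [Fr].

**Lemma 5.2.** *Let $R^-$ and $R^+$ be rectangles with $R^-\subset\operatorname{Int}R^+$. There are a finite invariant set $\Omega$ and a class $\eta\in H^1(M_\Omega;\mathbb Z)$ such that every closed orbit $\gamma$ in $M_\Omega$ satisfies*
$$\#(\gamma\cap R^-)\le\eta(\gamma)\le\#(\gamma\cap R^+).$$

*Proof.* Choose periodic points $x_1,x_2$ that are opposite corners of a rectangle $B$, with $R^-\subset\operatorname{Int}B$ and $B\subset\operatorname{Int}R^+$. For a power of $f$ they form a chain with $B_1=B_2=B$.

Lemma 5.1 gives an integer $N$ and points $y_1',y_2'$ close to the other two corners of $B$. The map $f^N$ sends the segment $[x_1,y_1']$ to $[x_1,y_2']$, and the segment $[x_2,y_2']$ to $[x_2,y_1']$. Put $u=[x_1,y_1']+[x_2,y_2']$. Then $u-f^N(u)$ bounds a quadrilateral $D$ with $R^-\subset\operatorname{Int}D$ and $D\subset\operatorname{Int}R^+$. Perturb $u$ slightly, keeping its endpoints fixed, so that it contains no other periodic point, and change $D$ accordingly.

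Let $\Omega$ be the union of the orbits of $x_1$, $x_2$ and $y_1'$. The disk $D$, together with the surface swept out by $u$ under the suspension flow for time $N$, is a 2-cycle relative to these orbits. Any other closed orbit misses the swept surface and crosses $D$ with constant sign. Let $\eta$ be the intersection number with this cycle, with the sign that makes these crossings positive. ∎

**Lemma 5.3.** *Given a chain, there are a finite invariant set $\Omega\supset\Sigma$ and a homomorphism $E$ from $H_1(M_\Omega)$ to a free abelian group of finite rank, such that the following hold for all large $n$.*

1. *$E(\gamma_n)=e_0+ne_1$, where $e_0,e_1$ are fixed linearly independent vectors.*
2. *$\gamma_n$ is the only closed orbit of $f$, on $F$ blown up along $\Omega$, with this value of $E$.*

*Proof.* Let $X$ consist of the points $x_i$ and the orbits of the points $y_i$. This set is compact and misses $\Sigma$. It accumulates only at the $x_i$, near which it lies on the two axes.

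*Rectangles along $X$.* Cover $X$ by pairwise disjoint small rectangles $R_a^+$, $a\in A$, as follows. One is centered at each $x_i$. It meets $X$ in $x_i$, a forward tail of the orbit of $y_i$, and a backward tail of the orbit of $y_{i+1}$, and it contains none of the points $y_l$. Each of the finitely many remaining points of $X$ gets a rectangle of its own, which we call a *single* rectangle. We arrange that $X\cap R_a^+\subset\operatorname{Int}R_a^-$ for slightly smaller rectangles $R_a^-$.

Write $a\to a'$ if $f(X\cap R_a^+)$ meets $R_{a'}^+$. This directed graph is one cycle through all the vertices, with an extra loop at each of the $j$ vertices that belong to the $x_i$. We take the rectangles so small that $f(R_a^+)\cup R_{a'}^+$ lies in a flat disk whenever $a\to a'$.

*The other rectangles.* Choose an open set $U$ with $X\subset U\subset\bigcup_{a\in A}R_a^-$. By compactness we can take it so small that $z\in U\cap R_a^-$ and $f(z)\in U\cap R_{a'}^-$ imply $a\to a'$.

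Choose an open set $V\supset\Sigma$ so small that $f(V)\cap U=\emptyset$ and that every periodic orbit contained in $V$ lies in $\Sigma$. Cover the compact set $F\setminus(U\cup V)$ by finitely many rectangles $R_a^-$, $a\in A'$, with slightly larger rectangles $R_a^+$ disjoint from $X$.

Apply Lemma 5.2 for each $a\in A\sqcup A'$. Let $\Omega$ be the union of $\Sigma$ and the resulting sets, and put $E=(\eta_a)_{a\in A\sqcup A'}$.

*Proof of (1).* Let $n$ be large. By (5.1), $\gamma_n$ lies in $U$ and misses $R_a^+$ for $a\in A'$. It visits each single rectangle once. It spends $n-k_i$ steps in the rectangle at $x_i$, where $k_i$ does not depend on $n$. Its least period is therefore $jn$, so it avoids $\Omega$. For an orbit in $U$ and $a\in A$, the two bounds in Lemma 5.2 coincide. This proves (1).

*Proof of (2).* The closed orbits on the boundary are multiples of finitely many. By (1), they can have the value $E(\gamma_n)$ for only finitely many $n$.

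Let $\gamma$ be an interior closed orbit with $E(\gamma)=E(\gamma_n)$. It misses $R_a^-$ for $a\in A'$, so it lies in $U\cup V$. It cannot pass from $V$ to $U$, and it cannot stay in $V$. So it lies in $U$.

Its itinerary is then a closed path in the graph that visits each vertex as often as $\gamma_n$ does. This path goes once around the cycle, so after a shift it equals the itinerary of $\gamma_n$. The vector joining corresponding points of the two orbits is periodic, and it is multiplied by $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ at each step. Hence it is zero, and $\gamma=\gamma_n$. ∎

### 5.3. Passing to the limit

**Proposition 5.4.** *Let $f\in\mathcal M_0$ be pseudo-Anosov, let $g=bfb^{-1}$ be discrete, and let $c\in K_0$. Then there is $\xi\in\overline{\langle f\rangle}$ such that $b\xi$ sends the conjugacy class of $c$ in $\widehat K_0$ to the conjugacy class of an element of $K_0$.*

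*Proof.* We may replace $f$ and $g$ by powers.

*Step 1: the curve as a limit of orbits.* Periodic points are dense. So, for a power of $f$, there is a chain that lifts to the universal cover of $S_0$ as a sequence $\tilde x_0,\dots,\tilde x_j$ with $c\,\tilde x_j=\tilde x_0$. Let $t_i\in\mathcal M_1$ be the lift of $f$ that fixes $\tilde x_i$. By Lemma 5.1, the element
$$\alpha_n=c\,t_j^n\cdots t_1^n$$
fixes a lift of $y_{1,n}$. So it represents $\gamma_n$ in $G_f$. If $n$ runs through multiples of $k!$ with $k\to\infty$, then $\alpha_n\to c$ in $\widehat{\mathcal M}_1$.

*Step 2: transporting $E$.* Take $\Omega$ and $E$ from Lemma 5.3. Let $\mathbf x$ list $\Omega\setminus P_0$, beginning with the odd-pronged singularities. Proposition 4.4 gives $m$, $\mathbf y$ and $b_r$. We choose $m$ so that $f^m$ and $g^m$ fix their singularities with their prongs. Put
$$f_r=[f^m,\mathbf x],\qquad g_r=[g^m,\mathbf y],$$
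and let $\beta\in\widehat{\mathcal M}_{r+1}$ lie over $b_r$. Lemma 4.3 applies from $f_r$ to $g_r$, and also from $g_r$ to $f_r$.

The group $G_{f_r}$ is the fundamental group of the $m$-fold cyclic cover of $M_\Omega$, so $E$ restricts to it. After tensoring the target with $\mathbb Z_2$, the map $E$ extends to the group $\widehat K_r\,G_{f_r}\cong\widehat K_r\rtimes\mathbb Z$. Conjugation by $\beta$ maps this group onto $\widehat K_r\,G_{g_r}$. Hence $E'(w)=E(\beta^{-1}w\beta)$ is a homomorphism on $G_{g_r}$.

*Step 3: a family of orbits of $g_r$.* Let $n$ be a large factorial. By Lemma 4.3, $\gamma_n$ is matched with a closed orbit of $g_r$ whose $E'$-value is $e_0+ne_1$. These values are pairwise non-proportional. So, for all but finitely many $n$, this orbit is given by a closed path $w_n$ in the graph of Lemma 2.1 for $g_r$.

Pass to an infinite set $\mathcal N$ of factorials, all divisible by $m$, for which the paths $w_n$ use the same set of edges. By Dickson's lemma, there are $n_0<n_1$ in $\mathcal N$ such that $w_{n_1}$ uses each edge at least as often as $w_{n_0}$. The difference of the edge counts is a nonnegative circulation. It is therefore a sum of closed paths $\zeta_1,\dots,\zeta_p$. Their total $E'$-value is $d\,e_1$, where $d=n_1-n_0$.

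Choose $n_2\in\mathcal N$ divisible by $d$. Each $\zeta_i$ has a vertex on $w_{n_2}$. Insert $\ell$ copies of each $\zeta_i$ into $w_{n_2}$ and multiply the labels. This gives elements
$$w(\ell)=u_0\,z_1^{\ell}\,u_1\cdots z_p^{\ell}\,u_p\in G_{g_r},\qquad E'(w(\ell))=e_0+(n_2+d\ell)\,e_1,$$
where the $u_i$ and $z_i$ are fixed elements of $G_{g_r}$.

For $\ell\ge0$, the element $w(\ell)$ represents a closed orbit of $g_r$, by Lemma 2.1(1). By Lemma 4.3 it is matched with a closed orbit of $f_r$ that has the same $E$-value. By Lemma 5.3(2), for large $\ell$, that orbit lies over $\gamma_{n_2+d\ell}$.

*Step 4: the limit.* Forget the points $*_1,\dots,*_r$, and denote images in $\widehat{\mathcal M}_1$ by bars. Let $\Xi\subset\widehat{\mathcal M}_1$ be the preimage of $\overline{\langle f\rangle}$. It is a compact group containing $\widehat K_0$ and $G_f$. By Step 3, for large $\ell$,
$$\bar w(\ell)=\bar\beta\,\xi_\ell\,\alpha_{n_2+d\ell}\,\xi_\ell^{-1}\bar\beta^{-1}\qquad\text{with }\xi_\ell\in\Xi.\tag{5.2}$$

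Put $\ell_0=-n_2/d$, which is an integer. Take $\ell=\ell_0+k!$, and let $k\to\infty$ along a subsequence for which $\xi_\ell$ converges to some $\xi_\infty$. Then $n_2+d\ell=d\cdot k!$, and (5.2) gives
$$\bar w(\ell_0)=(\bar\beta\xi_\infty)\,c\,(\bar\beta\xi_\infty)^{-1}.$$
The left side is discrete. The right side lies in $\widehat K_0$. Hence the left side lies in $K_0$. Let $\xi$ be the image of $\xi_\infty$ in $\widehat{\mathcal M}_0$. ∎

## 6. Proof of Theorem 3.4

The element $\xi$ in Proposition 5.4 depends on $c$. We therefore encode a whole generating set of $K_0$ in one curve on a surface with one more puncture.

Apply Proposition 4.4 with a nonempty tuple $\mathbf x$, and forget all its points but the first. We obtain pseudo-Anosov classes $f_1,g_1\in\mathcal M_1$ over $f^m,g^m$, and an element $b_1\in\widehat{\mathcal M}_1$ over $b$, with $b_1f_1b_1^{-1}=g_1$. The groups $\widehat{\mathcal M}_{r+1}$, $r\ge0$, form a tower for $(F,P_1)$. So Proposition 5.4 applies to $f_1$ and to elements of $K_1$.

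**A test curve.** Place the base point $*_2$ next to $*_1$, and let $\mu\in K_1$ be a small loop around $*_1$. Then $K_0$ is the quotient of $K_1$ by the normal closure of $\mu$. Let $c_0=1,c_1,\dots,c_k$ be distinct elements that generate $K_0$. Choose lifts $\tilde c_i\in K_1$, and put
$$c=\prod_{i=0}^k\tilde c_i\,\mu\,\tilde c_i^{-1}.$$
By Proposition 5.4, there is $\xi_1\in\overline{\langle f_1\rangle}$ such that $\beta=b_1\xi_1$ sends the conjugacy class of $c$ to the conjugacy class of some $c'\in K_1$.

Let $\vartheta$ be the automorphism of $\widehat K_0$ given by conjugation by $\beta$. The outer action of $\beta$ on $\widehat K_1$ is represented by an automorphism that fixes $\mu$ and induces $\vartheta$. Indeed, this holds for discrete elements, and it passes to limits by compactness. Hence $c'$ is conjugate in $\widehat K_1$ to $\prod_i d_i\mu d_i^{-1}$, where $d_i\in\widehat K_1$ lies over $\vartheta(c_i)$.

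In particular $c'$ is trivial in $K_0$. So it is a finite product $\prod_l\tilde h_l\,\mu^{\epsilon_l}\tilde h_l^{-1}$, with $\tilde h_l\in K_1$ and $\epsilon_l=\pm1$. Let $h_l\in K_0$ be the image of $\tilde h_l$. Put $D=\sum_l\epsilon_lh_l\in\mathbb Z[K_0]$, and let $T$ be the support of $D$.

**The automorphism $\vartheta$ preserves $K_0$.** Let $N\subset\widehat K_0$ be open and normal, and put $Q=\widehat K_0/N$. In the corresponding cover of $F\setminus P_1$, the group $Q$ permutes the punctures over $*_1$ simply transitively. The only possible relation among their classes in $\mathbb Z_2$-homology is that their sum is zero. Comparing the homology classes of the two expressions for $c'$ gives
$$\sum_{i=0}^k\vartheta(c_i)=q\,D+a\sum_{q'\in Q}q'\qquad\text{in }\mathbb Z_2[Q],$$
for some $q\in Q$ and $a\in\mathbb Z_2$.

Take $N$ so small that $|Q|>k+1+|T|$ and that the $\vartheta(c_i)$ are distinct in $Q$. Then $a=0$, and each $\vartheta(c_i)$ lies in $qT$ modulo $N$. Since $\vartheta(c_0)=1$, we obtain $\vartheta(c_i)\in T^{-1}T\cdot N$. The set $T^{-1}T\subset K_0$ is finite and does not depend on $N$. Therefore $\vartheta(c_i)\in K_0$ for all $i$, and $\vartheta$ restricts to an injective endomorphism of $K_0$.

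**It is induced by a homeomorphism.** Being a limit of pure mapping classes, $\vartheta$ sends each peripheral generator to a $\widehat K_0$-conjugate of itself. By §2.3 the image is then a $K_0$-conjugate. An injective endomorphism of a surface group that preserves the peripheral classes is induced by a covering map [He, Theorem 13.1]. Since $\chi(S_0)\ne0$, this covering is a homeomorphism.

The homeomorphism preserves orientation. If $P_0\ne\emptyset$, this is because it preserves the oriented peripheral classes. If $P_0=\emptyset$, it is because $\vartheta$ preserves the intersection form on $H_1(F;\mathbb Z_2)$.

We obtain $\theta\in\mathcal M_0$ with the same image in $\operatorname{Out}(\widehat K_0)$ as $b\xi$, where $\xi\in\overline{\langle f\rangle}$ is the image of $\xi_1$. Finally, $\theta f\theta^{-1}$ and $g$ agree in $\operatorname{Out}(\widehat K_0)$, so they are equal. ∎

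## 7. Concluding remarks

### 7.1. Periodic classes

Theorem 3.3 fails without the pseudo-Anosov hypothesis. Let $\varphi$ be the automorphism $x\mapsto e^{2\pi i/5}x$ of the genus two curve $y^2=x^5-1$. Its three fixed points have rotation numbers $\frac15,\frac15,\frac25$, so $\varphi$ is not conjugate to $\varphi^{-1}$.

However, the two classes are conjugate in $\operatorname{Sp}_4(\mathbb F_2)$, which is the symmetric group on six letters. By the Schur–Zassenhaus theorem, they are then conjugate in every extension of this group by a finite 2-group through which $\mathcal M$ maps onto it. So they are conjugate in the image of $\mathcal M$ in every $\operatorname{Out}(K_0/N)$ of Theorem 3.3.

### 7.2. Other coefficients and other filtrations

The prime 2 enters through the cover that orients the foliations. We have not proved Theorem 3.2 with coefficients in $\mathbb Q$. In particular, we do not know whether the graph counts $\widehat Z_n$ of [Wa], which have rational coefficients, suffice on their own.

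Our invariants are invariants of bundles. We have not shown that they extend to Goussarov–Habiro invariants of arbitrary 3-manifolds (see [Ma]), where surgeries are allowed along any surface.
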